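\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\IA}{{\mathbb A}}
\newcommand{\IF}{{\mathbb F}}
\newcommand{\IK}{{\mathbb K}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\s}{{\sigma}}

\begin{document}

\title{Lower bounds for effective semistable reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that resolution of singularities of families has exponential complexity in every positive residue characteristic $p$, already in fixed dimension. Over any discrete valuation ring of residue characteristic $p$, there are fourfolds of degree at most $d$ such that every semistable model, after any finite extension, has a component whose valuation on the original function field has ramification index at least $p^{d^\gamma}$, where $\gamma=\gamma(p)>0$. In equal characteristic, these fourfolds have purely inseparable alterations of bounded degree with good reduction. For threefolds, we get a superpolynomial bound, which is attained in equal characteristic. Over a base of dimension two, semistable reduction can require blowing up exponentially many distinct points of the base. For equations of bounded degree, the bounds become doubly exponential in the number of variables.
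\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $R$ denote a discrete valuation ring, with fraction field $K$ and uniformizer $s$. A \emph{semistable model} of a variety $X$ over $K$ is a regular scheme $X'$, proper and flat over a discrete valuation ring $R'$, whose generic fibre is birational to $X_{K'}$ and whose closed fibre is geometrically reduced with normal crossings. Here $R'$ dominates $R$, and its fraction field $K'$ is finite over $K$. (Varieties are geometrically integral throughout.) Semistable reduction is the relative form of log resolution of singularities. It exists in characteristic zero, also over bases of higher dimension \cite{KKMS}, \cite{AK}, \cite{ALT}, \cite{ATW}, and is conjectured in general.

In answer to a question of Birkar, Bierstone, Grigoriev, Milman and W{\l}odarczyk \cite{BGMW2} bound the degree of a log resolution of a variety of degree $d$ in $\IP^n$, in characteristic zero. Their bound, like that of \cite{BGMW1}, lies in the Grzegorczyk class $\cE^{n+3}$. It measures one algorithm, and so does not say how much growth is forced by the geometry. The aim of this article is to prove lower bounds, valid for every possible construction, for the relative problem in positive and mixed characteristic.

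From now on, the residue characteristic of $R$ is $p>0$. Let $q$ denote the smallest power of $p$ such that $q\geq 4$, and set $\gamma:=1/(8\log_2 q)$.

\begin{theorem}\label{thm:main}
For every $d\geq q^{10}$, there are a variety $X\subset\IP^6_K$ of dimension $4$ and degree at most $d$, a rational function $g\in K(X)$, and an integer $N\geq d^{\gamma}$, with the following property. The closed fibre of every weakly semistable model of $X$ has a component $D$ such that
\begin{equation}\label{eq:main}
\ord_D\, s = q^N\cdot\ord_D\, g .
\end{equation}
In particular, $q^N$ divides the ramification index of $R'$ over $R$.

There is also a variety $X\subset \IP^5_K$ of dimension $3$ and degree at most $d$ with the same property, where now $q^N\geq d^{(\log_q d)/16}$.
\end{theorem}

\emph{Weakly semistable} models are allowed toric singularities; see Definition \ref{def:model}. The model is not required to be projective, to dominate a given model, or to leave the generic fibre unchanged.

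Large base extensions occur for curves too, for instance as composita of many small extensions. The point of \eqref{eq:main} is that $g$ is defined over $K$. The exponential is thus carried by a single valuation of $K(X)$, and it survives on dividing by a Galois group (Remark \ref{rem:degree}). The next statement shows that, in equal characteristic, it is invisible to alterations in the sense of de Jong \cite{dJ}, and that the threefold bound is exact.

\begin{theorem}\label{thm:sharp}
Suppose that $K$ has characteristic $p$. The varieties in Theorem \ref{thm:main} can be chosen so that the following hold.
\begin{enumerate}
\item $K(X)$ has a purely inseparable extension of degree $q$ which is the function field of a variety with good reduction over $R$ (the product of an elliptic curve and a projective space).
\item The threefold has a smooth projective model over $R[s^{1/q^N}]$.
\end{enumerate}
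\end{theorem}

By contrast, a curve of genus $\geq2$ that is dominated by a curve with good reduction needs no base extension at all \cite{DM}.

If we bound the degrees of defining equations, rather than the degree of the variety, then we get a second exponential.

\begin{theorem}\label{thm:eqns}
Let $n\geq16$ and $d\geq q+5$. Then there is a variety $X\subset\IA^n_K$ of dimension $4$, defined by polynomials of degrees at most $d$, which has the property of Theorem \ref{thm:main} with $N\geq d^{\gamma n}$.
\end{theorem}

Over a base of dimension two, no amount of ramification is enough.

\begin{theorem}\label{thm:base}
Let $B=\Spec R[c]$. For every $d\geq q^{10}$, there are a variety $X\subset\IP^9_{K(c)}$ of dimension $6$ and degree at most $d$, and an integer $N\geq d^\gamma$, with the following property. If $X$ has a weakly semistable model over $B'$, then $B'\to B$ factors through the blowing-up of the ideal
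$$
(s,\ c^{q^N}-c).
$$
Moreover, $X$ is the closure of an affine variety given by equations over $\IZ[s,c]$ of degree at most $1$ in $s$ and at most $q$ in $c$.
\end{theorem}

For example, take $R=\IK[s]_{(s)}$, with $\IK$ algebraically closed. We get a family of degree at most $d$ over the plane such that every alteration of the plane over which the family becomes semistable contracts curves to at least $q^{d^\gamma}$ distinct points.

These results do not decide whether resolution of singularities or semistable reduction exists in characteristic $p$. Nor do they give a lower bound for resolution of a single variety over a field. They show that an effective theory of families cannot have polynomial bounds, even when $p$ is large compared with the dimension (the range in which resolution of singularities has been announced by Perry and Schreieder \cite{PS}).

The proof makes the process of reduction carry out a long computation. Our varieties are given by an equation $\Phi(Y)=u^{x_0}/s$, where $u$ is a function on an elliptic curve and $\Phi$ is additive modulo $p$. A translation of $Y$ replaces the right-hand side by $u^{x_1}/s^{1/q}$, a second translation replaces it by $u^{x_2}/s^{1/q^2}$, and so on. We choose $\Phi$ so that the exponents $x_0,x_1,\ldots$ are the successive states of a binary counter with about $\log d$ digits (Section \ref{sec:programs}). The last coordinate is translated only when the counter overflows. In Section \ref{sec:val}, we show that every weakly semistable model has a component on which $du\neq0$. On such a component, all of the translations are forced (Section \ref{sec:variety}).

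Several of the ingredients are classical. Polynomials like $\Phi$ define wound unipotent groups \cite{Oe}, and Kuhlmann \cite{Ku} used them to study the theory of $\IF_p((t))$. Repeated extraction of roots appears in Abhyankar's solution of the Artin--Schreier equation \cite{Ab} and in Epp's elimination of wild ramification \cite{Epp}. The relation between Frobenius and finite automata is due to Christol \cite{Ch}; see also \cite{Ked}. Section \ref{sec:val} is in the spirit of weak N\'eron models \cite{BLR}.

\section{Semistable models}\label{sec:models}

Let $B$ denote either $\Spec R$ or $\Spec R[c]$, let $F$ be its function field, and let $X$ be a variety over $F$. Let $B'\to B$ be a dominant morphism, where $B'$ is a normal integral Noetherian scheme whose function field $F'$ is finite over $F$. When $B=\Spec R$, we always take $B'=\Spec R'$, as in the introduction.

\begin{definition}\label{def:model}
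A \emph{weakly semistable model} of $X$ over $B'$ is a normal integral scheme $X'$, proper and flat over $B'$, together with a birational map from its generic fibre to $X_{F'}$, such that
\begin{enumerate}
\item there is a proper birational morphism $\widetilde X\to X'$, where $\widetilde X$ is regular and the reduced irreducible components of the geometric fibres are rational varieties;
\item every point of a geometric fibre of $X'\to B'$ has an \'etale neighbourhood which is \'etale over a reduced union of orbit closures in a normal toric variety.
\end{enumerate}
\end{definition}

The geometric fibres are reduced, by (2), so $X'\to B'$ is smooth at the generic points of its fibres.

\begin{examples}
(1) A semistable model is weakly semistable. So is a regular model over a base of any dimension whose geometric fibres are \'etale locally products of normal crossings varieties, as in \cite{ALT}.

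\smallskip\noindent
(2) A proper flat log smooth model with reduced geometric fibres, over a log regular base, is weakly semistable. This is the version in arbitrary characteristic of the notion of \cite{AK}. Condition (1) follows from toric resolution \cite{Ni}, and (2) from the local structure of log smooth morphisms \cite[Theorem 3.5]{Ka}.
\end{examples}

Let $E$ denote the elliptic curve over $R$ with Weierstrass equation
\begin{equation}\label{eq:E}
z^2+z=u^3\quad (p\neq3),\qquad\qquad z^2=u^3-u\quad (p=3).
\end{equation}
In both cases, the discriminant is a unit, $u$ defines a morphism $E\to\IP^1_R$, and $du\neq0$ at the generic point of the closed fibre. Let $E^\circ\subset E$ denote the open set where $u$ is a unit. The following lemma is the only reason for using $E$ in place of the $u$-line.

\begin{lemma}\label{lem:extend}
If $X'$ is a weakly semistable model, then every rational map $X'\dashrightarrow E$ over $R$ is a morphism.
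\end{lemma}

\begin{proof}
A rational section of a proper scheme over a regular integral Noetherian base extends to a section, provided that no geometric fibre contains a rational curve \cite[Proposition 6.2]{GLL}. So the map induces a morphism $\widetilde X\to E$. Let $\Gamma$ be the image of $\widetilde X$ in $X'\times_RE$. Then $\Gamma\to X'$ is proper and birational. Its fibres are finite, because a morphism from a rational variety to an elliptic curve is constant. Since $X'$ is normal, $\Gamma\to X'$ is an isomorphism.
\end{proof}

\section{Separating valuations}\label{sec:val}

Assume that $X$ is equipped with a dominant rational map to $E_F$, so that $u\in F(X)$. Let $L$ be an algebraic closure of $F$ containing $F'$. We consider valuations $v$ of $L$, of any rank, which are nonnegative on the coordinate ring of $B$ and satisfy $v(s)>0$. We write $V$ for the valuation ring of $v$, and $\kappa$ for its residue field. The field $\kappa$ is algebraically closed of characteristic $p$. Since $p\in sR$,
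\begin{equation}\label{eq:vp}
v(p)\geq v(s).
\end{equation}

\begin{definition}
An extension $w$ of $v$ to $L(X)$ is \emph{separating} if $w(u)=0$ and the residue of $u$ is not a $p$'th power in the residue field of $w$.
\end{definition}

\begin{lemma}\label{lem:smooth}
Let $S$ be a $V$-scheme of finite presentation whose generic fibre is integral, with function field $L(X)$. Let $\zeta$ be a generic point of the closed fibre at which $S$ is smooth over $V$. Then $\cO_{S,\zeta}$ is the ring of a valuation of $L(X)$ extending $v$. This valuation is separating if $u$ is a unit at $\zeta$ and $du\neq0$ in $\Omega_{\kappa(\zeta)/\kappa}$.
\end{lemma}

\begin{proof}
A neighbourhood of $\zeta$ is \'etale over some $\IA^r_V$, and $\zeta$ maps to the generic point of the closed fibre. The local ring of $\IA^r_V$ at that point is the ring of the Gauss valuation. A local ring of an \'etale algebra over a valuation ring, at a prime over the maximal ideal, is a valuation ring \cite[Tag 0ASJ]{Stacks}. The last assertion holds because the differential of a $p$'th power is zero.
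\end{proof}

\begin{lemma}\label{lem:centre}
Let $X'$ be a weakly semistable model of $X$ over $B'$, and let $b\in B'$ be a point where $s$ vanishes. Suppose that some valuation $v$ of $L$ with centre $b$ has a separating extension. Then the fibre $X'_b$ has a generic point $\eta$ such that \emph{every} valuation $v'$ of $L$ with centre $b$ has a separating extension with centre $\eta$.
\end{lemma}

\begin{proof}
Let $w$ be a separating extension of $v$, with residue field $\kappa_w$. Since $X'$ is proper over $B'$, $w$ has a centre $\xi\in X'_b$. By Lemma \ref{lem:extend}, $u$ defines a morphism $X'\to\IP^1_R$. Since $w(u)=0$, it follows that $u$ is a unit at $\xi$.

The morphism $\Spec\kappa_w\to X'$ factors through the geometric fibre $Z:=X'\times_{B'}\Spec\kappa$. Let $\zeta\in Z$ be its image. Then $\kappa(\zeta)\subset\kappa_w$, so $u(\zeta)$ is not a $p$'th power in $\kappa(\zeta)$. Choose an \'etale neighbourhood $(Z_1,\zeta_1)$ of $\zeta$ and an \'etale morphism $Z_1\to T$, where $T$ is a reduced union of orbit closures in a normal toric variety. The extension $\kappa(\zeta_1)/\kappa(\zeta)$ is separable, so $u(\zeta_1)$ is not a $p$'th power either. Since $\kappa$ is perfect,
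\begin{equation}\label{eq:du}
d\big(u(\zeta_1)\big)\neq0\quad\text{in }\ \Omega_{\kappa(\zeta_1)/\kappa}.
\end{equation}

Let $O\subset Z_1$ be the inverse image of the orbit containing the image of $\zeta_1$. Then $O$ is smooth, and the differential of $u|_O$ does not vanish at $\zeta_1$, by \eqref{eq:du}. The vector fields defined by the torus action preserve all monomial ideals, so they act on $T$ and on each orbit. They generate the tangent sheaf of each orbit, because an orbit in a normal toric variety is the quotient of the torus by a subtorus. These vector fields lift to $Z_1$. One of the lifts $\delta$ therefore satisfies $(\delta u)(\zeta_1)\neq0$.

Let $\eta_1$ be the generic point of a component of $Z_1$ through $\zeta_1$. Then $u$ and $\delta u$ are units at $\eta_1$, so $du$ does not vanish at $\eta_1$. The image $\eta$ of $\eta_1$ is a generic point of $X'_b$. At $\eta$, the morphism $X'\to B'$ is smooth, $u$ is a unit, and the section $du$ of $\Omega_{X'/B'}$ does not vanish.

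These three properties are preserved by base change. Given $v'$, with valuation ring $V'$, we apply Lemma \ref{lem:smooth} to $X'\times_{B'}\Spec V'$, at a generic point of the closed fibre lying over $\eta$.
\end{proof}

\section{Programs}\label{sec:programs}

\begin{definition}\label{def:program}
A \emph{program} is a quadruple $\cP=(\nu,M,\tau,x_0)$, where $2\leq\nu<q$, $M$ is a positive integer prime to $p$, $\tau=(\tau_0,\ldots,\tau_{\nu-1})$ is a sequence of nonnegative integers with $\tau_0=0$, and $x_0$ is a negative integer.

We say that $\cP$ \emph{halts in $N$ steps} if there are integers $x_j,\,y_j,\,\s_j$, $0\leq j<N$, starting with the given $x_0$, such that
\begin{align}
x_j&=M\s_j+qy_j, && 0\leq j\leq N-1,\label{eq:read}\\
x_{j+1}&=y_j+\tau_{\s_j}, && 0\leq j\leq N-2,\label{eq:write}
\end{align}
where $0\leq\s_j<\nu$ for $j\leq N-2$, and $\s_{N-1}=\nu$.
\end{definition}

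Thus each step reads a symbol $\s_j$ from the class of $x_j$ modulo $q$, divides by $q$, and adds a number depending on the symbol. We need programs with small entries that halt late. Write $[A]:=1$ if a statement $A$ is true, and $[A]:=0$ otherwise.

\begin{lemma}[A binary counter]\label{lem:counter}
Let $m\geq2$. The program
$$
\nu=3,\qquad M=q^m-1,\qquad \tau=(0,\ Mq^{m-1},\ M),\qquad x_0=-2
$$
halts in $N=m2^{m-1}+1$ steps.
\end{lemma}

\begin{proof}
Set $\s_j:=0$ for $j<0$, and
\begin{equation}\label{eq:sigma}
\s_j:=2\,[m\mid j]+[\s_{j-1}=2]+[\s_{j-m}=1],\qquad j\geq0.
\end{equation}
We first show that the value $3$ occurs for the first time at $j=m2^{m-1}$. Let
$$
C_r:=\sum_{i=1}^{m-1}[\s_{rm+i}=1]\,2^{i-1},\qquad r\geq-1 .
$$
Suppose that $0\leq r<2^{m-1}$, $\s_{rm}=2$ and $C_{r-1}=r$; this is true for $r=0$. For $1\leq i\leq m-1$, the symbol $\s_{rm+i}$ is the sum of the $i$'th binary digit of $r$ (from the right) and the carry $[\s_{rm+i-1}=2]$. The first carry is $1$. This is binary addition of $1$ to $r$, and all of these symbols are $\leq2$. If $r+1<2^{m-1}$, then $C_r=r+1$ and there is no final carry, so $\s_{(r+1)m}=2$, and we can continue by induction. If $r+1=2^{m-1}$, then there is a final carry, so $\s_{(r+1)m}=3$.

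Now let $i_j\in\{0,\ldots,m-1\}$ denote the residue of $-j$ modulo $m$, and set
\begin{align*}
x_j&:=-2q^{i_j}+M\Big([\s_{j-1}=2]+\sum_{i=0}^{m-1}[\s_{j+i-m}=1]\,q^i\Big),\\
y_j&:=-2q^{i_{j+1}}+M\sum_{i=0}^{m-2}[\s_{j+1+i-m}=1]\,q^i.
\end{align*}
Then $x_0=-2$. Moreover,
$$
x_{j+1}-y_j=M\big([\s_j=2]+[\s_j=1]\,q^{m-1}\big),
$$
which gives \eqref{eq:write}. Finally, \eqref{eq:read} follows from \eqref{eq:sigma} and the identity
$$
q\cdot q^{i_{j+1}}=q^{i_j}+M\,[m\mid j]. \qedhere
$$
\end{proof}

With one symbol fewer, we can still wait for two clocks to agree.

\begin{lemma}[Two clocks]\label{lem:clocks}
Let $m\geq2$. The program with $\nu=2$, $\tau=(0,0)$,
$$
M=(q^m-1)(q^{m+1}-1),\qquad x_0=-q^{m-1}(q^{m+1}-1)-q^m(q^m-1)
$$
halts in $N=m(m+1)$ steps.
\end{lemma}

\begin{proof}
Set $\s_j:=[m\mid j+1]+[m+1\mid j+1]$, $j\geq0$. The value $2$ occurs for the first time at $j=m(m+1)-1$. Define
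$$
x_j:=M\sum_{i\geq0}\s_{j+i}\,q^i\in\IZ_p .
$$
The sum consists of two geometric series, with ratios $q^m$ and $q^{m+1}$. Hence $x_j\in\IZ$, and $x_0$ has the stated value. Both \eqref{eq:read} and \eqref{eq:write} hold with $y_j:=x_{j+1}$.
\end{proof}

\section{The variety of a program}\label{sec:variety}

Let $\cP$ be a program that halts in $N$ steps. Set
\begin{equation*}
\Phi(Y):=\sum_{\s=0}^{\nu}u^{M\s}\,Y_\s^q-\sum_{\s=0}^{\nu-1}u^{\tau_\s}\,Y_\s,\qquad Y=(Y_0,\ldots,Y_\nu).
\end{equation*}
Note that $Y_0$ occurs in $\Phi$ as $Y_0^q-Y_0$.

\begin{definition}
$X(\cP)\subset E^\circ_K\times\IA^{\nu+1}$ denotes the hypersurface $\Phi(Y)=u^{x_0}/s$.
\end{definition}

Since $x_0<0$, $X(\cP)$ is the closed subscheme of $\IA_K^{\nu+3}$, with coordinates $(u,z,Y)$, defined by \eqref{eq:E} and
\begin{equation}\label{eq:X}
s\,u^{-x_0}\,\Phi(Y)=1.
\end{equation}

\begin{lemma}\label{lem:cover}
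$X(\cP)$ is a variety of dimension $\nu+1$. If $K$ has characteristic $p$, then there is a finite flat purely inseparable morphism $E^\circ_K\times\IA^\nu\to X(\cP)$ of degree $q$.
\end{lemma}

\begin{proof}
The equation is monic in $Y_0$, so $X(\cP)$ is flat over $E_K^\circ$. For the first assertion, it is therefore enough to show that the geometric fibres over $E_K^\circ$ are integral. In characteristic zero, this holds because the leading form of $\Phi$ is a diagonal form in at least three variables, and so is irreducible.

In characteristic $p$, the curve $E$ is defined over $\IF_p$. Pull $X(\cP)$ back by the endomorphism $(u,z)\mapsto(u^q,z^q)$ of $E^\circ_K$. We get the equation
$$
W^q-\sum_{\s=0}^{\nu-1}u^{q\tau_\s}Y_\s=u^{qx_0}/s,\qquad\text{where }\ W:=\sum_{\s=0}^\nu u^{M\s}Y_\s .
$$
We can use $W$ as a coordinate in place of $Y_\nu$, and then solve for $Y_0$. The pull-back is therefore $E_K^\circ\times\IA^\nu$. This proves both assertions.
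\end{proof}

The run of $\cP$ provides an approximate solution of the equation. Let $L$, $v$, $V$ and $\kappa$ be as in Section \ref{sec:val}. Let $t\in L$, where $v(t)\geq-v(s)$. Choose $t_j\in L$ such that $t_0=t$ and $t_{j+1}^q=t_j$, and define $A(t)=(A_0(t),\ldots,A_\nu(t))$ by
$$
A_\s(t):=\sum_{\substack{0\leq j<N\\ \s_j=\s}}u^{y_j}\,t_{j+1}\ \in L[u,u^{-1}].
$$
The symbol $\nu$ occurs only at the last step, so
\begin{equation}\label{eq:last}
A_\nu(t)=u^{y_{N-1}}\,t_N .
\end{equation}

\begin{lemma}\label{lem:translate}
The polynomial
$$
G_t(Z):=\Phi\big(A(t)+Z\big)-u^{x_0}t
$$
has coefficients in $V[u,u^{-1}]$, and its reduction is $\Phi(Z)+\beta$, for some $\beta\in\kappa[u,u^{-1}]$. If $K$ has characteristic $p$, then $G_t(Z)=\Phi(Z)$.
\end{lemma}

\begin{proof}
Expand each $(A_\s(t)+Z_\s)^q$ by the multinomial formula. By \eqref{eq:read} and \eqref{eq:write}, the pure $q$'th powers and the linear part of $\Phi$ together contribute
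$$
\Phi(Z)+\sum_{j=0}^{N-1}u^{x_j}t_j-\sum_{j=0}^{N-2}u^{x_{j+1}}t_{j+1}\ =\ \Phi(Z)+u^{x_0}t
$$
to $\Phi(A(t)+Z)$. Every other term has a multinomial coefficient divisible by $p$. Such a term, of degree $i$ in $Z$, contains $q-i$ factors $t_{j+1}$, each of value $\geq-v(s)/q$. By \eqref{eq:vp}, its coefficient has value $\geq i\,v(s)/q$. This is nonnegative, and is positive if $i>0$.
\end{proof}

For a separating valuation, the approximate solution is unique.

\begin{lemma}\label{lem:rigid}
Let $w$ be an extension of $v$ to a field $\Omega\supset L(u)$, such that $w(u)=0$ and the residue $\bar u$ is not a $p$'th power. Suppose that $Y\in\Omega^{\nu+1}$ and $\Phi(Y)=u^{x_0}t$. Then
$$
w\big(Y_\s-A_\s(t)\big)\geq0,\qquad \s=0,\ldots,\nu.
$$
\end{lemma}

\begin{proof}
Let $k$ denote the residue field of $w$. Since $\bar u^q$ is not a $p$'th power in $k^q$, the polynomial $T^q-\bar u^q$ is irreducible over $k^q$. So $1,\bar u,\ldots,\bar u^{q-1}$ are linearly independent over $k^q$. The integers $M\s$, $0\leq\s\leq\nu$, are distinct modulo $q$; hence the elements $\bar u^{M\s}$ are also linearly independent over $k^q$.

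Set $Z:=Y-A(t)$, so that $G_t(Z)=0$. Let $Z_\rho$ be a component of least value, and suppose that $w(Z_\rho)<0$. The polynomial $G_t$ has $w$-integral coefficients, degree $q$, and leading form $\sum u^{M\s}Z_\s^q$. Dividing by $Z_\rho^q$ and taking residues, we get
$$
\sum_{\s=0}^\nu\bar u^{M\s}\,\big(\overline{Z_\s/Z_\rho}\big)^q=0,
$$
a nontrivial linear relation over $k^q$. This is a contradiction.
\end{proof}

\section{Bounds on the ramification}\label{sec:ram}

\begin{theorem}\label{thm:program}
Suppose that $\cP$ halts in $N$ steps. Then the closed fibre of every weakly semistable model $X'\to\Spec R'$ of $X(\cP)$ has a component $D$ such that \eqref{eq:main} holds with $g=1/Y_\nu$.
\end{theorem}

\begin{proof}
Let $v$ be an extension to $L$ of the valuation of $R'$, and let $t=1/s$. Consider the hypersurface
$$
S:=\{G_t(Z)=0\}\subset E_V^\circ\times\IA^{\nu+1}.
$$
The translation $Y=A(t)+Z$ identifies its generic fibre with $X(\cP)_L$. By Lemma \ref{lem:translate}, the closed fibre is nonempty, and $\partial G_t/\partial Z_0=-1$ on it. So $S$ is smooth over $E_V^\circ$ along the closed fibre. In particular, $du\neq0$ at the generic points of the latter. By Lemma \ref{lem:smooth}, $v$ has a separating extension.

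By Lemma \ref{lem:centre}, $v$ then has a separating extension $w$ centred at the generic point $\eta$ of a component $D$ of the closed fibre of $X'$. By \eqref{eq:last}, $w(A_\nu(t))=-v(s)/q^N<0$. Lemma \ref{lem:rigid} therefore gives
$$
w(Y_\nu)=-v(s)/q^N .
$$
The ring $\cO_{X',\eta}$ is a discrete valuation ring dominated by $w$. So the restriction of $w$ to $K'(X(\cP))$ is a positive multiple of $\ord_D$, and \eqref{eq:main} follows.
\end{proof}

The closed fibre is reduced, so $\ord_D\,s$ is the ramification index of $R'$ over $R$. It remains to estimate the degrees.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cP$ be the program of Lemma \ref{lem:counter}, and let $X$ be the closure of $X(\cP)$ in $\IP^6_K$. The degree of \eqref{eq:X} is
$$
2+\max\big(3M+q,\ Mq^{m-1}+1\big)\leq q^{2m-1}.
$$
By the B\'ezout inequality, $\deg X\leq3q^{2m-1}\leq q^{2m}$. Take $m=\lfloor\frac12\log_qd\rfloor$. Then $\deg X\leq d$, and $N>2^m\geq d^\gamma$.

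For the threefold, use Lemma \ref{lem:clocks}. The degree of \eqref{eq:X} is $|x_0|+2M+q\leq3q^{2m+1}$, so the closure $X\subset\IP^5_K$ has degree at most $9q^{2m+1}\leq q^{2m+3}$. Take $m=\lfloor\frac12(\log_qd-3)\rfloor$. Then $\deg X\leq d$. Since $d\geq q^{10}$, we have $m\geq\frac14\log_qd$, so $q^N\geq q^{m^2}\geq d^{(\log_qd)/16}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(1) is a consequence of Lemma \ref{lem:cover}.

For (2), let $R'=R[s^{1/q^N}]$. The translation by $A(1/s)$ is defined over $K'$. By Lemma \ref{lem:translate}, it identifies $X(\cP)_{K'}$ with the base change of the $\IF_p$-variety
$$
X_0:=\{\Phi(Z)=0\}\subset E^\circ_{\IF_p}\times\IA^{\nu+1}.
$$
If $\nu=2$, then $X_0$ is a threefold, so it is birational to a smooth projective variety over $\IF_p$, by the theorem of Cossart and Piltant \cite{CP}. The base change of the latter to $R'$ is the required model.
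\end{proof}

The same argument shows that $q^N$ is the exact minimal ramification index for the fourfold in equal characteristic, whenever $X_0$ has a smooth proper birational model.

\begin{proof}[Proof of Theorem \ref{thm:eqns}]
Let $P=q^e$ be the largest power of $q$ that is $\leq d$; then $P>\sqrt d$. Let $l:=\lfloor(n-7)/2\rfloor\geq n/4$, and let $\cP$ be the program of Lemma \ref{lem:counter} with $m=el$. Write $a_0:=u$, and introduce new variables $a_1,\ldots,a_l,\,b_0,\ldots,b_l$, subject to
$$
a_i=a_{i-1}^P\ \ (1\leq i\leq l),\qquad ub_0=a_l,\qquad b_i=b_{i-1}^P\ \ (1\leq i<l),\qquad b_l=b_{l-1}^{P/q}.
$$
Where $u$ is a unit, these equations determine the new variables, and give $b_0=u^M$ and $b_l=u^{Mq^{m-1}}$. Together with \eqref{eq:E} and
$$
s\,u^2\Big(\sum_{\s=0}^3b_0^\s\,Y_\s^q-Y_0-b_lY_1-b_0Y_2\Big)=1,
$$
they define a variety in $\IA_K^{2l+7}\subset\IA_K^n$ isomorphic to $X(\cP)$. All the equations have degree at most $\max(P,q+5)\leq d$. Finally,
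$$
N>2^{el}=P^{\,l/\log_2q}\geq d^{\gamma n},
$$
and Theorem \ref{thm:program} applies.
\end{proof}

\begin{remark}\label{rem:degree}
Theorem \ref{thm:main} is also a lower bound for degrees, as measured in \cite{BGMW2}. Let $X''\subset\IP_R^{n'}$ be a normal flat model of $K(X)$ over $R$ itself, and suppose that the valuation $\ord_D$ is centred at the generic point of a divisor of $X''$. This is the case, for example, if $X''$ is the quotient of $X'$ by an action of the Galois group of $K'/K$. By \eqref{eq:main}, the multiplicity of that divisor in the closed fibre is divisible by $q^N$. So the fibres of $X''$ have degree at least $q^N$, whatever the value of $n'$.
\end{remark}

\section{Blowing up the base}\label{sec:base}

We prove Theorem \ref{thm:base} by running the counter on two inputs, $1/s$ and $c/s$, and comparing the outputs. Let $\cP$ be the program of Lemma \ref{lem:counter} with $m=\lfloor\frac14\log_qd\rfloor$. Then $N>2^m\geq d^\gamma$. Set $Q:=q^N$. Let $X^\circ\subset E^\circ_{K(c)}\times\IA^4\times\IA^4$ be defined by
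\begin{equation}\label{eq:family}
\Phi(Y)=u^{x_0}/s,\qquad \Phi(Y')=c\,u^{x_0}/s,\qquad Y'_3=c\,Y_3 .
\end{equation}

The projection $X^\circ\to X(\cP)_{K(c)}$ is flat, because the second equation is monic in $Y_0'$. Its geometric generic fibre is a level set of
$$
\sum_{\s=0}^2\big(u^{M\s}\,Y_\s'^{\,q}-u^{\tau_\s}\,Y'_\s\big).
$$
In characteristic zero, this fibre is integral, because the leading form is irreducible. In characteristic $p$, the polynomial is $\ell_1^q-\ell_2$, where $\ell_1=\sum u^{M\s/q}Y'_\s$ and $\ell_2=\sum u^{\tau_\s}Y'_\s$. These linear forms are independent, since they have the same coefficient of $Y'_0$ and different coefficients of $Y'_1$; so the fibre is an affine plane. In both cases, it follows that $X^\circ$ is a variety of dimension $6$.

Eliminate $Y_3'$ and multiply the first two equations by $su^2$. Then $X^\circ\subset\IA^9$ is given by \eqref{eq:E} and two equations of degree at most $q^{2m-1}$. Their coefficients have degree at most $1$ in $s$ and at most $q$ in $c$. The closure $X\subset\IP^9_{K(c)}$ has degree at most $3q^{4m-2}\leq d$.

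\begin{lemma}\label{lem:criterion}
Let $v$ be a valuation as in Section \ref{sec:val}, where $B=\Spec R[c]$. Then $v$ has a separating extension to $L(X)$ if and only if $v(c^Q-c)\geq v(s)$.
\end{lemma}

\begin{proof}
Let $t=1/s$. Choose roots $t_j$ of $t$ and $c_j$ of $c$ as in Section \ref{sec:variety}, and use the roots $c_jt_j$ of $ct$. In the coordinates $Z=Y-A(t)$, $Z'=Y'-A(ct)$, the equations \eqref{eq:family} become
\begin{equation}\label{eq:family2}
G_t(Z)=0,\qquad G_{ct}(Z')=0,\qquad Z'_3-cZ_3=u^{y_{N-1}}\,\theta,
\end{equation}
where $\theta:=(c-c_N)\,t_N$, by \eqref{eq:last}. We have
$$
s\,\theta^Q=(c-c_N)^Q\equiv c^Q-c\pmod{pV}.
$$
So, by \eqref{eq:vp}, $v(\theta)\geq0$ if and only if $v(c^Q-c)\geq v(s)$.

Suppose that $w$ is a separating extension of $v$. By Lemma \ref{lem:rigid}, applied to both $t$ and $ct$, the functions $Z_3$ and $Z_3'$ are $w$-integral. Hence $v(\theta)\geq0$.

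Conversely, if $v(\theta)\geq0$, then \eqref{eq:family2} defines a scheme $S$ over $E_V^\circ$ with generic fibre $X^\circ_L$. By Lemma \ref{lem:translate}, its closed fibre is nonempty, and the Jacobian determinant of \eqref{eq:family2} with respect to $(Z_0,Z_0',Z_3')$ equals $1$ on it. So $S$ is smooth over $E_V^\circ$ along the closed fibre, and Lemma \ref{lem:smooth} provides a separating extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:base}]
Suppose that $X$ has a weakly semistable model over $B'$. We have to show that the ideal $(s,\,c^Q-c)\,\cO_{B',b}$ is principal, for every $b\in B'$. We can assume that $s$ vanishes at $b$. Let $f:=(c^Q-c)/s$.

By Lemmas \ref{lem:centre} and \ref{lem:criterion}, either $v(f)\geq0$ for every valuation $v$ of $L$ with centre $b$, or $v(f)<0$ for every such $v$. The normal local domain $\cO_{B',b}$ is the intersection of the valuation rings of $F'$ that dominate it, and each of these extends to $L$. So $f\in\cO_{B',b}$ in the first case, and $1/f\in\cO_{B',b}$ in the second. In both cases, the ideal is principal.
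\end{proof}

\begin{remark}[\bf Summary remark]
Properness of $X'$ was used only to give a separating valuation a centre. So the bound of Theorem \ref{thm:main} holds already for the local problem of finding a semistable neighbourhood of the centre of one explicit valuation. In terms of the hierarchy used in \cite{BGMW1}, \cite{BGMW2}, the functions in $\cE^2$ have polynomial growth. In positive residue characteristic, therefore, no function in $\cE^2$ bounds the ramification on $K(X)$ of the components of a semistable model in dimension $3$, or the number of points of the base that have to be blown up in relative dimension $6$.
\end{remark}

\end{document}
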